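\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[ruled,linesnumbered]{algorithm2e}
\DontPrintSemicolon
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Time}{\mathcal{T}}
\newcommand{\otilde}{\tilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\omc}{\omega_{\mathrm{curr}}}

\title{Exact Linear Programming with a\\ Linear Number of Approximate Solves}
\author{Claude}
\date{Autonomous unpublished manuscript}

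\begin{document}
\maketitle

\begin{abstract}
We give faster algorithms for exactly solving linear programs with $n$ variables, $m$ equations, arbitrary real costs and right-hand sides, and a constraint matrix of circuit imbalance $\kappa$. Tardos's framework, in both its original and its modern form, reduces this problem to $O(nm)$ linear programs of low precision. We show that $O(n)$ such programs suffice deterministically, and that $\otilde(m^2)$ suffice with randomization. This improves the best known running time from $\otilde(mn^{\omega+1}\log\kappa)$ to $\otilde(n^{\omega+1}\log\kappa)$ for the current value of the matrix multiplication exponent $\omega$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

Linear programming is a basic tool of optimization and algorithm design. We study it in the standard form
\begin{equation}\label{eq:lp}
\min\ c^\top x\quad\text{subject to}\quad Ax=b,\quad x\ge 0,
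\end{equation}
where $A\in\R^{m\times n}$ has rank $m$. In many applications the matrix $A$ describes a combinatorial structure and is well behaved, whereas $b$ and $c$ are capacities, demands or prices of arbitrary magnitude.

The cost of solving \eqref{eq:lp} \emph{approximately} is now quite well understood. Interior point methods (IPMs) reach inverse-polynomial accuracy in roughly the time of one matrix multiplication \cite{CLS19,Bra20}, and in nearly linear time on tall dense instances \cite{BLL21}. Their running times grow with the number of digits of accuracy. No fixed number of digits identifies an optimal solution when $b$ and $c$ are arbitrary.

Tardos \cite{Tar86} showed that \eqref{eq:lp} can nevertheless be solved \emph{exactly} in time independent of $b$ and $c$. For integer $A$, her framework solves $O(nm)$ rounded linear programs. Vavasis and Ye \cite{VY96} obtained a result of this kind for real $A$ with a layered IPM. Dadush, Natura and V\'egh \cite{DNV20} then extended Tardos's framework to real matrices and approximate solvers. They make $O(nm)$ approximate solves to accuracy $1/\poly(n\kappa)$, where $\kappa$ bounds the \emph{circuit imbalance} of $A$, the largest absolute entry of any simplex tableau. For example, $\kappa=1$ for totally unimodular matrices, and for integer matrices $\kappa$ is at most the largest absolute subdeterminant. Their running time is $\otilde(mn^{\omc+1}\log\kappa)$.\footnote{We use $\otilde(\cdot)$ to suppress $\poly\log n$ factors, and $\log\kappa$ in a running time stands for $\log(2\kappa)$. We write $\omega$ for the matrix multiplication exponent and $\omc<2.372$ for the bound on it used in \cite{DNV20,Bra20} and their updates. Running times count arithmetic operations and comparisons.} See Table~\ref{tab:results}.

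Very recently, OpenAI \cite{Ope26} removed the dependence on $\kappa$ altogether, resolving Smale's ninth problem \cite{Sma98}. The best bound of that type known to us is $O(nm^2+m^{50})$ \cite{SP26}. For well-conditioned matrices with $n$ comparable to $m$, the bound of \cite{DNV20} is far smaller and, to our knowledge, remains the state of the art.

All of the $\kappa$-dependent methods above have a quadratic bottleneck: $O(nm)$ solves in \cite{Tar86,DNV20}, and $O(n^2)$ ``crossover events'' in \cite{VY96}. The goal of this paper is to remove it.

\subsection{Our Results}\label{sec:results}

We give a deterministic reduction with $O(n)$ approximate solves and a randomized one with $\otilde(m^2)$. Both treat the solver as a black box.

Our reductions resemble the framework of Graur, Sidford and Tu \cite{GST26} for discounted Markov decision processes (MDPs). They evaluate a policy, shift the rewards by its values, solve the shifted instance to a fixed relative accuracy, and discard actions. They also show that choosing the policy at random discards many actions at once. Our randomized reduction follows this plan with bases in place of policies. The obstacle is that in an MDP the nonzero primal variables of a basic solution lie within a factor $\poly(m,1/(1-\gamma))$ of each other, where $\gamma$ is the discount factor, so only the dual solution has many scales. In \eqref{eq:lp} both solutions can have many scales, and the two sets of scales interact.

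\paragraph{From Approximate Solutions to Exact Solutions.}
We only ask the solver to handle instances with bounded data.

\begin{definition}[Approximate Solver]\label{def:solver}
An \emph{approximate solver} receives $R\ge2$ and a feasible program $\min\{w^\top z: Mz=g,\ 0\le z\le u\}$. Here $M$ has full row rank, $u\ge\one$, and all entries of $M,g,w,u$ have absolute value at most $R$. It returns $z$ with $0\le z\le u$ and $\|Mz-g\|_\infty\le1/R$ whose cost exceeds the optimum by at most $1/R$. We write $\Time(k,r,R)$ for its running time on instances with at most $k$ variables and at most $r$ equations.
\end{definition}

In the statements below, \eqref{eq:lp} is assumed to have an optimal solution, and an upper bound $\kappa\ge1$ on the circuit imbalance is given. Remark~\ref{rem:assumptions} removes both assumptions from Corollary~\ref{cor:det}.

\begin{theorem}[Deterministic Reduction]\label{thm:det}
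An optimal solution of \eqref{eq:lp} can be computed deterministically with $O(n)$ calls to an approximate solver, each of cost $\Time(2n,m,\poly(n\kappa))$, and $\otilde(n^2m^{\omega-1})$ additional time.
\end{theorem}

With the solver of van den Brand \cite{Bra20} (see Appendix~\ref{app:solvers}), this improves on \cite{DNV20} by a factor of $m$, up to logarithmic factors.

\begin{corollary}\label{cor:det}
There is a deterministic algorithm that solves \eqref{eq:lp} exactly in $\otilde(n^{\omc+1}\log\kappa)$ time.
\end{corollary}

This is the time that the same solver needs to obtain $n\log\kappa$ bits of accuracy. In that sense, arbitrary real $b$ and $c$ cost no more than $n\log\kappa$ bits of precision.

The source of the saving is as follows. Tardos's framework consists of two nested loops, which in effect visit the pairs (primal scale, dual scale) one at a time. We show that the work at one such pair involves only the variables whose current primal and dual upper bounds are close to that pair. Pairs that are far apart along an anti-diagonal of the grid involve disjoint sets of variables, so one block-diagonal call handles them together. The grid has $O(nm)$ cells but only $O(n)$ anti-diagonals. The algorithm does not know the scales, which appear only in its analysis.

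\paragraph{Randomization for Tall Programs.}
When $n$ is much larger than $m$, most dual scales belong to variables that play no role. Shifting the costs by a random basis lets us skip these scales, as a random policy does in \cite{GST26}.

\begin{theorem}[Randomized Reduction]\label{thm:rand}
An optimal solution of \eqref{eq:lp} can be computed with $O(m^2\log^2n)$ calls to an approximate solver, each of cost $\Time(6n,m,\poly(n\kappa))$, and $\otilde(nm^{\omega+1})$ additional time. The output is always correct, and the bounds hold in expectation and with high probability.
\end{theorem}

Combining both reductions with the solver of \cite{BLL21} gives the following.

\begin{corollary}\label{cor:rand}
There is a randomized algorithm that, with high probability, solves \eqref{eq:lp} exactly in time
$\otilde\big(\min\{n,m^2\}\cdot(nm^{\omega-1}+(nm+m^{2.5})\log\kappa)\big)$.
\end{corollary}

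\begin{table}
\centering
\begin{tabular}{|c|c|c|}
\hline
Paper & Method & Number of main steps\\\hline
\cite{Tar86} & Rounding (integer $A$) & $O(nm)$ rounded programs\\\hline
\cite{VY96} & Layered IPM & $\otilde(n^{3.5}\log\kappa)$ iterations\\\hline
\cite{DHNV24} & Scale-invariant layered IPM & $\otilde(n^{2.5}\log\kappa)$ iterations\\\hline
\cite{DNV20} & Proximity & $O(nm)$ approximate solves\\\hline\hline
Theorem~\ref{thm:det} & Deterministic reduction & $O(n)$ approximate solves\\\hline
Theorem~\ref{thm:rand} & Randomized reduction & $\otilde(m^2)$ approximate solves\\\hline
\end{tabular}
\caption{Exact algorithms for \eqref{eq:lp} whose running time depends only on $A$. The bound of \cite{DHNV24} also holds for the smallest $\kappa$ attainable by rescaling columns.}
\label{tab:results}
\end{table}

We do not improve the exponent of \cite{SP26} for matrices with unrestricted $\kappa$, and we prove no lower bound on the number of solves.

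\subsection{Additional Related Work}\label{sec:related}

\paragraph{Proximity-Based Algorithms.}
Decomposing the difference of two solutions into circuits is the standard way to prove proximity theorems \cite{CGST86,DNV20}. We use it in Lemmas~\ref{lem:sign} and~\ref{lem:proximity}. See \cite{ENV22} for a survey of circuit imbalances. Frank and Tardos \cite{FT87} replace the data by equivalent integers using lattice reduction, at the price of $O(n^3+n^2\log(n\Delta))$ bits when $A$ is integral with subdeterminants at most $\Delta$. Tardos's theorem has recently been extended to separable convex quadratic objectives \cite{CLM26}.

\paragraph{Layered Interior Point Methods.}
The idea of sorting variables by scale and working in the minors defined by this order is due to Vavasis and Ye \cite{VY96}. Later IPMs refine it \cite{DHNV24} or bound their iteration counts by the straight line complexity of the central path \cite{ADLNV22,DKNOV26}. These methods follow one path, on which all variables share a common duality gap parameter. We impose no such coupling, which is what allows many scales to advance at once. Our schedule resembles the familiar evaluation of a dynamic programming table by anti-diagonals.

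\paragraph{Sampling.}
Clarkson's algorithm \cite{Cla95} reduces a tall program to $O(m\log n)$ exact solves with $O(m^2)$ variables each. With \cite{DNV20} this gives $\otilde(m^4)$ approximate solves, and with Theorem~\ref{thm:det} it gives $\otilde(m^3)$. These solves are small, so that route is faster than Corollary~\ref{cor:rand} for very large $n$. The potential in Section~\ref{sec:rand} replaces the count of policies in \cite{GST26}. It is closely related to the sampling lemma of Karger, Klein and Tarjan \cite{KKT95}.

\subsection{Paper Organization}

Section~\ref{sec:prelim} collects notation and basic facts. Section~\ref{sec:det} presents the framework and proves Theorem~\ref{thm:det}. Section~\ref{sec:rand} proves Theorem~\ref{thm:rand}. Appendix~\ref{app:solvers} states the two solvers that we use and derives the corollaries.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General Notation.}
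Inequalities between vectors are coordinatewise, and a maximum over an empty set of nonnegative numbers is $0$. We write $\row A$ for the row space of $A$, $A_J$ for the columns in $J$, and $T[I,J]$ for a submatrix. Whenever we delete columns, we also delete the equations that become redundant.

\paragraph{Linear Programs.}
A vector $s\in c+\row A$ with $s\ge0$ is \emph{dual feasible}. A feasible $x^*$ and a dual feasible $s^*$ form an \emph{optimal pair} if $x_j^*s_j^*=0$ for all $j$. Every primal optimal solution forms an optimal pair with every dual optimal solution. For any feasible $x$, the dual optimal solutions are the dual feasible vectors that minimize $x^\top s$.

\paragraph{Basis Evaluation.}
A \emph{basis} is a set $B$ of $m$ linearly independent columns. To \emph{evaluate} $B$ is to compute the tableau $T=A_B^{-1}A$, with rows indexed by $B$, and the shifted data $\bar b=A_B^{-1}b$ and $\bar c=c-T^\top c_B$. For all $x$ with $Ax=b$ and all $s\in c+\row A$,
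\begin{equation}\label{eq:shift}
\bar b=Tx\qquad\text{and}\qquad s=\bar c+T^\top s_B .
\end{equation}
Given an order of the columns, the \emph{greedy basis} consists of the columns that are not spanned by earlier ones. Its tableau satisfies
\begin{equation}\label{eq:echelon}
T_{ij}=0\quad\text{whenever $j$ precedes $i$.}
\end{equation}
The greedy basis can be found and evaluated in $O(nm^{\omega-1})$ time by computing a reduced row echelon form (see, e.g., \cite{JPS13}).

\paragraph{Circuit Imbalance.}
Let $\kappa_A\ge1$ be the largest absolute value of an entry of a tableau of $A$ (and $1$ if $A$ has no rows). A nonzero vector of a subspace is \emph{elementary} if its support is minimal. The following facts are standard \cite{ENV22}.

\begin{fact}\label{fact:kappa}
Let $\kappa\ge\kappa_A$.
\begin{enumerate}
\item The nonzero entries of an elementary vector of $\ker A$ or $\row A$ are within a factor $\kappa$ of each other in absolute value.
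\item The bound $\kappa$ remains valid after deleting, copying or negating columns. It is also valid for the submatrix $T[B\cap J,J]$ of a tableau, for any $J$, and for block-diagonal matrices formed from such submatrices.
\end{enumerate}
\end{fact}

\begin{proof}
Let $g$ be elementary in $\ker A$ and $j\in\supp g$. Extend $\supp g\setminus\{j\}$ to a basis. Then $g_i/g_j=-T_{ij}$ for the other $i\in\supp g$. Let $h$ be elementary in $\row A$ and $i\in\supp h$. The columns outside $\supp h$ have rank $m-1$, and a basis of them together with $i$ is a basis whose tableau has $h/h_i$ as row $i$. This proves the first claim.

For the second claim, let $D$ be a basis of $M=T[B\cap J,J]$. Then $(B\setminus J)\cup D$ is a basis of $A$, and its tableau contains $M_D^{-1}M$ as a submatrix. After deleting columns, extend a basis in the same way. The remaining operations only repeat tableau entries up to sign and add zeros.
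\end{proof}

Every vector $z$ of a subspace of $\R^n$ has a \emph{conformal decomposition}: it is a sum of at most $n$ elementary vectors $g$, each satisfying $g_jz_j>0$ for all $j\in\supp g$ \cite{Roc69}. We use this through the next lemma, whose conclusion does not depend on the norms of the two vectors.

\begin{lemma}\label{lem:sign}
Let $M$ have $k$ columns and let $\lambda\ge k\kappa_M$. Let $u\in\ker M$ and $v\in\row M$ satisfy $u_iv_i>0$. Then some $j$ has $u_jv_j<0$, $|u_j|\ge|u_i|/\lambda$ and $|v_j|\ge|v_i|/\lambda$.
\end{lemma}

\begin{proof}
A conformal decomposition of $u$ has a term $g$ with $|g_i|\ge|u_i|/k$. By Fact~\ref{fact:kappa}, every $j\in\supp g$ has $|u_j|\ge|g_j|\ge|u_i|/\lambda$. Choose a term $h$ for $v$ in the same way. Since $g^\top h=0$ and $g_ih_i>0$, some $j$ has $g_jh_j<0$. This $j$ has the required properties.
\end{proof}

\section{From Approximate Solutions to Exact Solutions}\label{sec:det}

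In this section we present our framework (Algorithm~\ref{alg:settle}), analyze it, and prove Theorem~\ref{thm:det}. We assume throughout that \eqref{eq:lp} has an optimal solution. Fix $\lambda\ge\max\{10,n\kappa_A\}$ and put
\[
H=4\lambda,\qquad K=\lambda^4,\qquad \Gamma=K^{13},\qquad R=\lambda^3\Gamma .
\]

The algorithm maintains \emph{bounds} $X_j,S_j\in[0,\infty]$, which are initially infinite. They are \emph{valid} if $x^*\le X$ and $s^*\le S$ for every optimal pair. An index $j$ is \emph{settled} if $X_j=0$ or $S_j=0$. Setting $X_j=0$ is the analogue of discarding an action. The algorithm runs until all indices are settled.

\paragraph{Staircases.}
View each unsettled index as the point $(X_j,S_j)$. List the distinct points that are maximal in the coordinatewise order as $(X^1,S^1),\dots,(X^\ell,S^\ell)$, where
\[
X^1>\dots>X^\ell>0\qquad\text{and}\qquad 0<S^1<\dots<S^\ell .
\]
We call these points \emph{corners}. Assign each unsettled index to a corner that dominates it, and raise its bounds to that corner. Let $G_t$ be the \emph{group} of indices assigned to corner $t$. Let $G_0=\{j:S_j=0\}$, let $G_{\ell+1}$ consist of the other settled indices, and put $S^0=X^{\ell+1}=0$. We call this structure a \emph{staircase}. During a round we will remove corners, scale them and move indices between groups, and groups may then be empty.

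To \emph{evaluate} a staircase, order the columns as $G_0,G_1,\dots,G_{\ell+1}$ and evaluate the greedy basis $B$. For an interval $[p,q]\subseteq[1,\ell]$, its \emph{window} is $J=G_p\cup\dots\cup G_q$. We measure the shifted data in the window by
\[
a(p,q)=\max_{i\in B\cap J}|\bar b_i|\qquad\text{and}\qquad d(p,q)=\max_{j\in J}|\bar c_j|,
\]
and we define the \emph{thresholds}
\begin{equation}\label{eq:thresholds}
\alpha(p,q)=\max\{X^{q+1},\,a(p,q)/\Gamma\},\qquad
\beta(p,q)=\max\{S^{p-1},\,d(p,q)/\Gamma\}.
\end{equation}
These are finite, since only $X^1$ and $S^\ell$ can be infinite. By \eqref{eq:shift} and \eqref{eq:echelon}, every optimal pair satisfies
\begin{equation}\label{eq:data}
a(p,q)\le\lambda\max_{j\in G_p\cup\dots\cup G_{\ell+1}}x_j^*,\qquad
d(p,q)\le\lambda\max_{j\in G_0\cup\dots\cup G_q}s_j^* .
\end{equation}

\paragraph{Rounds.}
A subroutine \texttt{Label} splits a window $J$ into two parts. On one part, $J_X$, the primal bound can be set to $K\alpha(p,q)$. On the other, $J_S$, the dual bound can be set to $K\beta(p,q)$. Each round uses \texttt{Label} in two steps.

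The \emph{merge} step removes unnecessary corners. Call $[p,q]$ \emph{mergeable} if
\[
a(p,q)\le\Gamma X^q\qquad\text{and}\qquad d(p,q)\le\Gamma S^p .
\]
Every subinterval of a mergeable interval is mergeable. If the bounds are valid, every single corner is mergeable by \eqref{eq:data}. A mergeable interval has $\alpha(p,q)\le X^q$ and $\beta(p,q)\le S^p$, so all of its indices can be moved to its two end corners at the cost of a factor $K$. The \emph{advance} step then applies \texttt{Label} to all short intervals.

\begin{algorithm}[ht]
\caption{Settling all indices using an approximate solver}\label{alg:settle}
$X_j\gets\infty$ and $S_j\gets\infty$ for all $j$.\;
\While{some index is unsettled}{
  Build a staircase and evaluate it.\;
  \tcp{Merge.}
  Scanning from the left, split $[1,\ell]$ into intervals, each the longest mergeable interval with its starting point. Apply \texttt{Label} to this family.\;
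  For each of these intervals $[p,q]$, move $J_X$ to group $q$ and $J_S$ to group $p$, and remove the corners strictly between $p$ and $q$.\;
  Multiply the remaining corners by $K$, renumber them, and set the bounds of each unsettled index to the corner of its group.\;
  \tcp{Advance. All thresholds refer to the staircase evaluated in the next line.}
  Evaluate the new staircase. Apply \texttt{Label} to every interval of at most four corners.\;
  For each of these intervals $[p,q]$, set $X_j\gets\min\{X_j,K\alpha(p,q)\}$ for $j\in J_X$ and $S_j\gets\min\{S_j,K\beta(p,q)\}$ for $j\in J_S$.\;
}
\Return $Z=\{j:S_j=0\}$.\;
\end{algorithm}

The analysis has three parts. Section~\ref{sec:label} implements \texttt{Label}. Section~\ref{sec:progress} shows that every round lowers a potential whose initial value is $O(n)$. Section~\ref{sec:combine} combines the two and recovers an optimal solution.

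\subsection{Labeling Windows via Shifted Data}\label{sec:label}

In this section we prove the following guarantee for \texttt{Label}.

\begin{lemma}\label{lem:label}
Consider an evaluated staircase with valid bounds and a family of disjoint intervals. With one call to an approximate solver, of cost $\Time(2n,m,R)$, and $O(nm)$ further operations, we can split the window of each interval $[p,q]$ of the family into $J_X$ and $J_S$ so that every optimal pair satisfies
\[
x_j^*\le K\alpha(p,q)\quad(j\in J_X),\qquad s_j^*\le K\beta(p,q)\quad(j\in J_S).
\]
\end{lemma}

For one interval, with window $J$ and thresholds $\alpha,\beta$, define the \emph{local instance}
\[
M=T[B\cap J,J],\qquad g=\frac{\bar b_{B\cap J}}{\lambda\alpha},\qquad w=\frac{\bar c_J}{\lambda\beta}.
\]
If $\alpha=0$, then $\bar b_{B\cap J}=0$ and we set $g=0$. The instance is then the same as the one obtained from any $\alpha>0$. The only other property of $\alpha$ that we use, that it bounds $x^*$ on the indices after $J$, also holds for any $\alpha>0$. So the argument below gives $x^*_j\le K\alpha$ on $J_X$ for every $\alpha>0$, and hence for $\alpha=0$. The same applies to $\beta$. We therefore assume that $\alpha,\beta>0$.

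Fix an optimal pair and put $\xi^*=x_J^*/(\lambda\alpha)$ and $\sigma^*=s_J^*/(\lambda\beta)$. For a family of intervals, let $M$ be the block-diagonal matrix of the individual matrices, and concatenate each of $g,w,\xi^*,\sigma^*$. Then $M$ has at most $n$ columns and $m$ rows, it contains an identity matrix of full size, and $\kappa_M\le\kappa_A$. Moreover $\|g\|_\infty,\|w\|_\infty\le\Gamma$ by \eqref{eq:thresholds}, and $\xi^*,\sigma^*$ are nonnegative with $\xi_j^*\sigma_j^*=0$.

We need two helper lemmas. The first says that the indices outside a window have little effect on it.

\begin{lemma}\label{lem:local}
There are $\hat\xi$ with $M\hat\xi=g$ and $\hat\sigma\in w+\row M$ such that $\|\hat\xi-\xi^*\|_\infty\le1$ and $\|\hat\sigma-\sigma^*\|_\infty\le1$.
\end{lemma}

\begin{proof}
It suffices to treat one window. Let $P$ and $Q$ be the indices before and after $J$. Validity and \eqref{eq:thresholds} give $s_j^*\le\beta$ on $P$ and $x_j^*\le\alpha$ on $Q$. By \eqref{eq:shift} and \eqref{eq:echelon},
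\[
\bar b_{B\cap J}=Mx_J^*+T[B\cap J,Q]\,x_Q^*,\qquad
s_J^*=\bar c_J+M^\top s^*_{B\cap J}+T[B\cap P,J]^\top s^*_{B\cap P}.
\]
The last terms of these two identities have infinity norm at most $\lambda\alpha$ and $\lambda\beta$, respectively. Obtain $\hat\xi$ from $\xi^*$ by adding $T[B\cap J,Q]x_Q^*/(\lambda\alpha)$ on the coordinates $B\cap J$, where $M$ is the identity. Take $\hat\sigma=w+M^\top\sigma^*_{B\cap J}$.
\end{proof}

An optimal pair of the local instance could have both members small at some index, which would give no information about that index. To prevent this, we add a convex piecewise linear term to the objective, in the role usually played by a logarithmic barrier.

\begin{lemma}\label{lem:solve}
One call to the solver, of cost $\Time(2n,m,R)$, gives a vector $\xi$ with the following property. There exist $\tilde\xi$ with $M\tilde\xi=g$ and $\|\tilde\xi-\xi\|_\infty\le1$, and $\sigma\in w+\row M$, such that for every $j$:
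\begin{enumerate}
\item[(a)] $\xi_j\ge-1$ and $\sigma_j\ge-1$;
\item[(b)] if $\xi_j\ge H+1$, then $\sigma_j\le0$;
\item[(c)] if $\sigma_j\ge H+1$, then $\xi_j\le0$;
\item[(d)] if $\xi_j\le H-1$, then $\sigma_j\ge H-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f:[-1,\infty)\to\R$ be continuous, with $f(-1)=0$, slope $-H$ on $[-1,H]$ and slope $1$ on $[H,\infty)$. Consider
\begin{equation}\label{eq:localprogram}
\min\ F(\xi)=w^\top\xi+\sum_jf(\xi_j)\quad\text{subject to}\quad M\xi=g,\quad\xi\ge-\one .
\end{equation}
The vector $\hat\xi$ of Lemma~\ref{lem:local} is feasible. On the feasible set, $w^\top\xi$ and $\hat\sigma^\top\xi$ differ by a constant. Since $\hat\sigma_j\ge-1$, each function $\hat\sigma_jt+f(t)$ is bounded below. Hence \eqref{eq:localprogram} has a finite optimum $F^\circ$.

Substitute $\xi=-\one+z+z'$ with $0\le z\le(H+1)\one$ and $z'\ge0$. As $f(-1+z_j+z_j')\le-Hz_j+z_j'$, with equality for a suitable split of each value, \eqref{eq:localprogram} is equivalent to a linear program with matrix $[M\ M]$. Its costs are $w-H\one$ and $w+\one$, up to an additive constant in the objective. An optimal basis of this program gives an optimal $\xi^\circ$, a vector $\sigma\in w+\row M$ and a basis $D$ of $M$ with three properties:
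\begin{itemize}
\item $\xi^\circ_j$ minimizes $e_j(t)=\sigma_jt+f(t)$ over $t\ge-1$, for every $j$, and in particular $\sigma_j\ge-1$;
\item $\xi_j^\circ\in\{-1,H\}$ for $j\notin D$;
\item $\sigma_j\in\{-1,H\}$ for $j\in D$.
\end{itemize}
The entries of $M_D^{-1}M$ are at most $\kappa_A$ in absolute value, and they include those of $M_D^{-1}$. Therefore $\|\xi^\circ\|_\infty\le\lambda(\Gamma+H)\le2\lambda\Gamma$. Likewise $\|\sigma-w\|_\infty\le\lambda(\Gamma+H)\le2\lambda\Gamma$, since $\sigma-w=(M_D^{-1}M)^\top(\sigma-w)_D$.

We can thus impose $z'\le3\lambda\Gamma\one$ without changing the optimum. All data are then bounded by $R$, and we call the solver. Its output gives $\xi\ge-\one$ with $\|M\xi-g\|_\infty\le1/R$ and $F(\xi)\le F^\circ+1/R$. Correct $\xi$ on the identity columns to obtain $\tilde\xi$ with $M\tilde\xi=g$ and $\|\tilde\xi-\xi\|_\infty\le1/R$. Since $w-\sigma\in\row M$, we have $(w-\sigma)^\top\xi^\circ=(w-\sigma)^\top\tilde\xi$, and so
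\[
\sum_j\big(e_j(\xi_j)-\min e_j\big)=F(\xi)-F^\circ+(w-\sigma)^\top(\tilde\xi-\xi)\le\frac{1+2n\lambda\Gamma}{R}\le1 .
\]
Each summand is nonnegative, so $e_j(\xi_j)\le e_j(t)+1$ for all $j$ and all $t\ge-1$.

We have already shown (a). For (b), take $t=H$ to get $(\sigma_j+1)(\xi_j-H)\le1$. For (c), all slopes of $e_j$ are at least $1$, and $t=-1$ gives $\xi_j+1\le1$. For (d), take $t=H$ to get $(H-\sigma_j)(H-\xi_j)\le1$.
\end{proof}

We can now prove the guarantee for \texttt{Label}.

\begin{proof}[Proof of Lemma~\ref{lem:label}]
Compute $\xi$ by Lemma~\ref{lem:solve}. Put $j$ in $J_X$ if $\xi_j\le H-1$, and in $J_S$ otherwise. This does not depend on the optimal pair that we fixed. Let $u=\hat\xi-\tilde\xi\in\ker M$ and $v=\sigma-\hat\sigma\in\row M$. Then
\begin{equation}\label{eq:uv}
|u_j-(\xi_j^*-\xi_j)|\le2\qquad\text{and}\qquad|v_j-(\sigma_j-\sigma_j^*)|\le1 .
\end{equation}

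We claim that no index $j$ with $u_jv_j<0$ satisfies either
\begin{equation}\label{eq:forbidden}
|u_j|>H+3\ \text{ and }\ |v_j|>2,\qquad\text{or}\qquad|u_j|>3\ \text{ and }\ |v_j|>H+2 .
\end{equation}
Suppose first that $u_j>0>v_j$. In both cases of \eqref{eq:forbidden}, the bounds \eqref{eq:uv} and (a) give $\xi_j^*>\xi_j+1\ge0$ and $\sigma_j^*>\sigma_j+1\ge0$. This contradicts $\xi^*_j\sigma^*_j=0$. Suppose next that $u_j<0<v_j$. Then $\xi_j\ge|u_j|-2$ and $\sigma_j\ge|v_j|-1$ by \eqref{eq:uv}. The first case of \eqref{eq:forbidden} now contradicts (b), and the second contradicts (c). This proves the claim.

Let $i\in J_X$ and $\xi_i^*>0$. Then $\sigma_i^*=0$, so $v_i\ge H-2>2\lambda$ by (d) and \eqref{eq:uv}. If $u_i>\lambda(H+3)$, Lemma~\ref{lem:sign} would give an index in the first case of \eqref{eq:forbidden}. Hence
\[
\xi_i^*\le u_i+\xi_i+2\le\lambda(H+3)+H+1\le5\lambda^2 .
\]
Let $i\in J_S$ and $\sigma_i^*>0$. Then $\xi_i^*=0$, so $u_i<-(H-3)<-3\lambda$. If $v_i<-\lambda(H+2)$, Lemma~\ref{lem:sign} would give an index in the second case of \eqref{eq:forbidden}. Also $\sigma_i<H+1$ by (c). Hence
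\[
\sigma_i^*\le\sigma_i-v_i+1\le\lambda(H+2)+H+2\le5\lambda^2 .
\]
Undoing the scaling and using $5\lambda^3\le K$ completes the proof.
\end{proof}

\subsection{Progress of a Round}\label{sec:progress}

In this section we bound the number of rounds. First note that the bounds stay valid. Building a staircase only raises them, and the advance step is justified by Lemma~\ref{lem:label}. In the merge step, an index of $J_X$ has $x_j^*\le KX^q$ and $s_j^*\le S^q$, and an index of $J_S$ has $x_j^*\le X^p$ and $s_j^*\le KS^p$. Settled indices remain settled.

Fix an optimal pair. We measure the bounds on a logarithmic scale from which all ranges far from the entries of this pair have been removed. For $t\in[0,\infty]$, let $\varphi(t)$ be the length of the set
\[
(-\infty,\log_Kt]\ \cap\bigcup_{j:\,x_j^*>0}\big[\log_Kx_j^*-12,\ \log_Kx_j^*\big].
\]
Define $\psi$ from $s^*$ in the same way. The function $\varphi$ is nonnegative, continuous and nondecreasing, and
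\begin{equation}\label{eq:phi}
\varphi(Kt)\le\varphi(t)+1,\qquad
\varphi(K^{-12}x_j^*)=\varphi(x_j^*)-12\ \text{ if }x_j^*>0,\qquad
\varphi(\infty)\le12\,|\supp x^*| .
\end{equation}
The same holds for $\psi$ with $s^*$. Our potential is
\[
\Phi=\max\{\varphi(X_j)+\psi(S_j):j\text{ unsettled}\},
\]
with $\Phi=-\infty$ when all indices are settled.

\begin{lemma}\label{lem:progress}
Every round of Algorithm~\ref{alg:settle} decreases $\Phi$ by at least $1$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the value at the start of the round, and let $(X^t,S^t)$ denote the corners \emph{before} the merge step. Each of them is the point of an unsettled index, so $\varphi(X^t)+\psi(S^t)\le\Phi$. Fix an unsettled index $j$. After the merge step its bounds are $(KX^\tau,KS^\tau)$ for some $\tau$. We show that at the end of the round either $j$ is settled or $\varphi(X_j)+\psi(S_j)\le\Phi-1$. By \eqref{eq:phi} this is immediate unless
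\begin{equation}\label{eq:front}
\varphi(X^\tau)+\psi(S^\tau)>\Phi-3,
\end{equation}
which we now assume.

Let $\alpha_0$ be the largest $t\ge0$ with $\varphi(t)\le\varphi(X^\tau)-4$, and let $\alpha_0=0$ if there is no such $t$. Then $\alpha_0<X^\tau$, and every $t>\alpha_0$ has $\varphi(t)>\varphi(X^\tau)-4$. Define $\beta_0$ from $\psi$ and $S^\tau$ in the same way. The corners with $X^t>\alpha_0$ and $S^t>\beta_0$ form an interval $I=[p_0,q_0]$ containing $\tau$. Corners after $I$ have $X^t\le\alpha_0$, and corners before $I$ have $S^t\le\beta_0$.

\smallskip
\emph{Step 1: the optimal pair is small on $I$.} We claim that for every index $i$,
\begin{equation}\label{eq:small}
x_i^*\le KX^{p_0}\ \Longrightarrow\ x_i^*\le K^{12}\alpha_0,\qquad\quad
s_i^*\le KS^{q_0}\ \Longrightarrow\ s_i^*\le K^{12}\beta_0 .
\end{equation}
Since $S^{p_0}>\beta_0$, we have $\psi(S^{p_0})>\psi(S^\tau)-4$. With \eqref{eq:front} this gives
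$\varphi(X^{p_0})\le\Phi-\psi(S^{p_0})<\varphi(X^\tau)+7$. If $0<x_i^*\le KX^{p_0}$, then by \eqref{eq:phi},
\[
\varphi(K^{-12}x_i^*)=\varphi(x_i^*)-12\le\varphi(X^{p_0})-11<\varphi(X^\tau)-4 .
\]
Hence $K^{-12}x_i^*\le\alpha_0$. The second implication is symmetric.

\smallskip
\emph{Step 2: at most four corners of $I$ survive the merge.} Before the merge, all indices in groups from $p_0$ onward have $x_i^*\le X^{p_0}$. By \eqref{eq:data} and \eqref{eq:small},
\[
a(p_0,q_0)\le\lambda K^{12}\alpha_0\le\Gamma X^{q_0}.
\]
Symmetrically, $d(p_0,q_0)\le\Gamma S^{p_0}$. So $I$ and all its subintervals are mergeable. Consider the interval chosen by the scan that contains $p_0$. If it ends before $q_0$, then the next one starts inside $I$ and extends at least to $q_0$. Thus $I$ meets at most two chosen intervals, and each of them keeps at most two corners.

\smallskip
\emph{Step 3: the advance step moves $j$.} The surviving corners of $I$ form an interval $[p,q]$ of the new staircase. It has at most four corners, and its window contains $j$. The next corner of the new staircase, if there is one, has first coordinate at most $K\alpha_0$. All indices in the new groups from $p$ onward have $x_i^*\le KX^{p_0}$. So \eqref{eq:data}, applied to the new staircase, and \eqref{eq:small} give $a(p,q)\le\Gamma\alpha_0$. Therefore $\alpha(p,q)\le K\alpha_0$, and symmetrically $\beta(p,q)\le K\beta_0$.

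After the advance step, $X_j\le K^2\alpha_0$ or $S_j\le K^2\beta_0$. By symmetry, assume the former. If $\alpha_0=0$, then $j$ is settled. Otherwise
\[
\varphi(X_j)+\psi(S_j)\le\big(\varphi(\alpha_0)+2\big)+\big(\psi(S^\tau)+1\big)\le\varphi(X^\tau)+\psi(S^\tau)-1\le\Phi-1 .\qedhere
\]
\end{proof}

\subsection{Putting Everything Together}\label{sec:combine}

We now summarize the guarantees of the framework and deduce Theorem~\ref{thm:det}. Part (ii) of the next theorem will be used in Section~\ref{sec:rand}.

\begin{theorem}[Guarantees of Algorithm~\ref{alg:settle}]\label{thm:framework}
Algorithm~\ref{alg:settle} keeps its bounds valid. Each round makes at most $11$ solver calls of cost $\Time(2n,m,R)$ and takes $O(nm^{\omega-1}+n\log n)$ additional time. Moreover:
\begin{enumerate}
\item[(i)] It stops after at most $12n+1$ rounds.
\item[(ii)] Let $s^*$ be dual optimal and let $t\ge0$ be an integer. Every $j$ with $s_j^*\ge K^{-t}\|s^*\|_\infty>0$ has $X_j=0$ after at most $12m+t+1$ rounds.
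\end{enumerate}
\end{theorem}

\begin{proof}
Validity was shown in Section~\ref{sec:progress}. The merge step uses one family of disjoint intervals. For $k\le4$, the intervals with exactly $k$ corners split into $k$ families of disjoint intervals, according to their starting points modulo $k$. This gives $1+(1+2+3+4)=11$ calls. The remaining work consists of sorting, two evaluations and $O(nm)$ further operations.

Initially $\Phi=\varphi(\infty)+\psi(\infty)\le12(|\supp x^*|+|\supp s^*|)\le12n$. While some index is unsettled, $\Phi\ge0$. So (i) follows from Lemma~\ref{lem:progress}.

For (ii), pair $s^*$ with a basic optimal solution $x^*$, so that initially $\Phi\le12m+\psi(\infty)$. While $j$ is unsettled,
\[
\Phi\ge\psi(S_j)\ge\psi(s_j^*)\ge\psi(\|s^*\|_\infty)-t=\psi(\infty)-t .
\]
Hence $j$ is settled after $12m+t+1$ rounds. Since $S_j\ge s_j^*>0$, it has $X_j=0$.
\end{proof}

The same proof gives $O(h)$ rounds if the nonzero entries of some optimal pair are covered by $h\ge1$ intervals of the form $[t,\lambda t]$.

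It remains to turn the output into a solution. Call a set $Z$ of columns \emph{conclusive} if
\begin{itemize}
\item some feasible solution is supported on $Z$,
\item every feasible solution supported on $Z$ is optimal, and
\item some vector of $c+\row A$ vanishes on $Z$.
\end{itemize}
The output of Algorithm~\ref{alg:settle} is conclusive. Indeed, an optimal pair has $x^*$ supported on $Z$ and $s^*$ vanishing on $Z$.

\begin{lemma}\label{lem:extract}
An optimal solution of \eqref{eq:lp} can be obtained by computing two conclusive sets, one for \eqref{eq:lp} and one for a program on a subset of its columns, and solving one linear system.
\end{lemma}

\begin{proof}
Let $Z$ be conclusive for \eqref{eq:lp}. Consider the program with matrix $A_Z$, right-hand side $b$ and costs $c_j'=(2\lambda)^j$. It is feasible and has positive costs, so it has an optimal solution. Let $Z'\subseteq Z$ be conclusive for it, and let $s\in c'+\row A_Z$ vanish on $Z'$.

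Suppose that an elementary vector $g\in\ker A_Z$ is supported on $Z'$. Then $c'^\top g=s^\top g=0$. But if $j$ is the largest index of $\supp g$, Fact~\ref{fact:kappa} gives
\[
\sum_{i<j}c_i'|g_i|\le\frac{n\kappa_A}{2\lambda}\,c_j'|g_j|<c_j'|g_j|,
\]
a contradiction. So the columns in $Z'$ are independent, and $A_{Z'}x=b$ has a unique solution. This solution is nonnegative because $Z'$ is conclusive, and it is optimal for \eqref{eq:lp} because $Z$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Take $\lambda=10n\kappa$, so that $R=\poly(n\kappa)$. Run Algorithm~\ref{alg:settle} on the two programs of Lemma~\ref{lem:extract}. By Fact~\ref{fact:kappa}, the same $\lambda$ is admissible for both. Theorem~\ref{thm:framework} gives the stated bounds.
\end{proof}

\begin{remark}\label{rem:assumptions}
Corollary~\ref{cor:det} does not need the two standing assumptions. For any basis $B$ with complement $N$, the dual of \eqref{eq:lp} is a standard form program in $s$ with matrix $[-T_N^\top\ \ I]$. The nonbasic parts of its tableaus are the negated transposes of those of $A$, so it has the same circuit imbalance. We can therefore compute a dual optimal solution in the same time. Feasibility of \eqref{eq:lp} is decided by solving $\min\{\one^\top x':Ax-Ax'=b,\ x,x'\ge0\}$, which always has an optimal solution and has the same circuit imbalance. Dual feasibility is decided likewise.

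If $\kappa$ is unknown, try the values $2n,(2n)^2,(2n)^4,\dots$ in turn. Abandon a run when a step is undefined or its time bound is exceeded, and accept a result only after checking exactly that it is an optimal pair. The time bounds of the runs grow geometrically, so the last one dominates.
\end{remark}

\section{Randomized Reduction}\label{sec:rand}

In this section we prove Theorem~\ref{thm:rand}. By Theorem~\ref{thm:framework}(ii), $O(m)$ rounds suffice to discard all columns whose dual value is close to the largest one. Following \cite{GST26}, we first shift the costs by a random basis. We then discard every column whose dual value is at least as large as all dual values on that basis.

One step has no counterpart in \cite{GST26}. Every policy of an MDP is feasible, but a random basis usually is not, so its reduced costs alone do not reveal the right scale. We find this scale by a binary search with feasibility tests.

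Throughout, $\lambda=10n\kappa$, which is admissible for all the programs below, as they have at most $3n$ columns. For a set $E$ of columns, $\mathrm{LP}(E)$ denotes \eqref{eq:lp} restricted to $E$. We call $E$ \emph{feasible} if $\mathrm{LP}(E)$ is.

\begin{algorithm}[ht]
\caption{Finding a conclusive set using random bases}\label{alg:random}
$E\gets\{1,\dots,n\}$.\;
\For{phase $=1,2,\dots$}{
  Order $E$ uniformly at random and evaluate the greedy basis $B$ of $A_E$, obtaining $\bar c\in\R^E$.\;
  Find the least $\rho\in\{0\}\cup\{|\bar c_j|:j\in E\}$ such that $\bar c\ge-\rho\one$ and $E_\rho=\{j\in E:\bar c_j\le\rho\}$ is feasible.\label{line:rho}\;
  \lIf{$\rho=0$}{\Return $E_0$.}
  $E'\gets\{j\in E:\bar c_j\le(\lambda+1)\rho\}$.\;
  Run Algorithm~\ref{alg:settle} on $\mathrm{LP}(E')$ for at most $12m+2$ rounds, and set $E\gets\{j\in E':X_j>0\}$.\;
}
\end{algorithm}

Fix a dual optimal solution $s^*$ of \eqref{eq:lp}. As long as $\mathrm{LP}(E)$ has the same optimal value as \eqref{eq:lp}, the restriction $s_E^*$ is dual optimal for it. The next lemma describes one phase.

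\begin{lemma}\label{lem:phase}
Suppose that $\mathrm{LP}(E)$ has the same optimal value as \eqref{eq:lp}, and let $\theta=\max_{i\in B}s_i^*$. A phase can be implemented with one evaluation and $O(m\log n)$ rounds of Algorithm~\ref{alg:settle}. If it returns, its output is conclusive for \eqref{eq:lp}, and it always returns when $\theta=0$. Otherwise, it preserves the optimal value and removes every $j\in E$ with $s_j^*\ge\theta$.
\end{lemma}

For the proof we need a proximity bound of a standard kind (compare \cite{DNV20}).

\begin{lemma}\label{lem:proximity}
If $\mathrm{LP}(E)$ has an optimal solution and $\rho>0$ satisfies the conditions of Line~\ref{line:rho}, then $\mathrm{LP}(E)$ has a dual optimal solution $s^0$ with $\|s^0-\bar c\|_\infty\le\lambda\rho$.
\end{lemma}

\begin{proof}
Take any dual optimal $s$ and a conformal decomposition of $s-\bar c\in\row A_E$. Call a term \emph{large} if all its nonzero entries exceed $\rho$ in absolute value. Scale each large term down until its smallest nonzero absolute value equals $\rho$, and let $s^0$ be $\bar c$ plus the resulting terms. Every term now has infinity norm at most $\kappa\rho$, so $\|s^0-\bar c\|_\infty\le\lambda\rho$.

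We check that $s^0\ge0$. If $s_j\le\bar c_j$, then $s_j^0\ge s_j$. If $s_j>\bar c_j$, then either no large term is nonzero at $j$ and $s_j^0=s_j$, or $s_j^0\ge\bar c_j+\rho\ge0$.

Finally, a large term $h$ is nonnegative on $E_\rho$, since $h_j<0$ with $j\in E_\rho$ would give $s_j\le\bar c_j+h_j<0$. Thus $x^\top s^0\le x^\top s$ for a feasible $x$ supported on $E_\rho$, and $s^0$ is dual optimal.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
\emph{Implementation.} The conditions in Line~\ref{line:rho} are monotone in $\rho$ and hold for the largest candidate. So a binary search finds $\rho$ with $O(\log n)$ feasibility tests. To test $E_\rho$, give its columns cost $0$ and add the \emph{artificial} columns $A_B$ and $-A_B$ with cost $1$. This program has an optimal solution. Run Algorithm~\ref{alg:settle} on it for at most $12m+1$ rounds. If $E_\rho$ is feasible, the cost vector itself is dual optimal, so Theorem~\ref{thm:framework}(ii) with $t=0$ shows that all artificial columns end with $X_j=0$. If $E_\rho$ is infeasible, validity prevents this outcome.

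\emph{Returning.} By \eqref{eq:shift}, $\|\bar c-s_E^*\|_\infty\le\lambda\theta$. Hence $\bar c\ge-\lambda\theta\one$, and $\bar c_j\le\lambda\theta$ on the support of an optimal solution of $\mathrm{LP}(E)$. The largest candidate not exceeding $\lambda\theta$ therefore satisfies both conditions, so
\[
\rho\le\lambda\theta .
\]
In particular, $\theta=0$ implies $\rho=0$. If $\rho=0$, then $\bar c$ is dual feasible for $\mathrm{LP}(E)$ and vanishes on the feasible set $E_0$. So every feasible solution supported on $E_0$ is optimal. As $\bar c$ is the restriction of a vector in $c+\row A$, the set $E_0$ is conclusive.

\emph{Discarding.} Let $\rho>0$. Take $s^0$ from Lemma~\ref{lem:proximity}, let $\mu=\rho/(\lambda\theta)\in(0,1]$, and put $s'=(1-\mu)s^0+\mu s_E^*$. Then $s'$ is dual optimal for $\mathrm{LP}(E)$, and
\[
\|s'-\bar c\|_\infty\le\lambda\rho+\mu\lambda\theta=(\lambda+1)\rho .
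\]
So $s_j'>0$ for $j\in E\setminus E'$, and these columns vanish in every optimal solution. Hence $\mathrm{LP}(E')$ has the same optimal value, and $s'_{E'}$ is dual optimal for it, with $\|s'_{E'}\|_\infty\le2(\lambda+1)\rho$. Every $j\in E'$ with $s_j^*\ge\theta$ satisfies
\[
s_j'\ge\mu\theta=\rho/\lambda\ge K^{-1}\|s'_{E'}\|_\infty .
\]
By Theorem~\ref{thm:framework}(ii) with $t=1$, all these columns are removed. By validity, removing the columns with $X_j=0$ preserves the optimal value.
\end{proof}

To count phases, the analysis in \cite{GST26} uses the number of remaining policies. We use a potential suited to greedy bases. Give each column an independent uniform priority $U_j\in[0,1]$. Let $B(E)$ be the greedy basis of $E$ in order of increasing priority, which is distributed as in Algorithm~\ref{alg:random}. Let $E(p)=\{j\in E:U_j\le p\}$, and define
\[
\Psi(E)=\int_0^1\frac{\E[\rank A_{E(p)}]}{p}\,dp .
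\]
This quantity is nonnegative and monotone in $E$. Since the expected rank is at most $\min\{pn,m\}$, we have $\Psi(E)\le m(1+\ln(n/m))$.

\begin{lemma}\label{lem:potential}
Conditioned on the earlier phases, with probability at least $1/2$ a phase either returns or decreases $\Psi(E)$ by at least $1/2$.
\end{lemma}

\begin{proof}
For any set $F$ of columns and any $e\in F$, removing $e$ lowers the rank of $F(p)$ exactly when $U_e\le p$ and $e$ is not spanned by $(F\setminus\{e\})(p)$. These two events are independent, so
\begin{equation}\label{eq:marginal}
\Psi(F)-\Psi(F\setminus\{e\})=\int_0^1\Pr\big[e\text{ is not spanned by }(F\setminus\{e\})(p)\big]\,dp=\Pr[e\in B(F)] .
\end{equation}

List the columns of $E$ with $s_j^*>0$ as $e_1,\dots,e_k$, in nonincreasing order of $s^*_j$. Let
\[
p_i=\Pr\big[e_i\in B(E\setminus\{e_1,\dots,e_{i-1}\})\big].
\]
Removing other columns cannot push $e_i$ out of the greedy basis, so $\Pr[e_i\in B(E)]\le p_i$.

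If $p_1+\dots+p_k<1/2$, then with probability at least $1/2$ the basis contains none of $e_1,\dots,e_k$. In that event $\theta=0$, and the phase returns by Lemma~\ref{lem:phase}.

Otherwise, let $r$ be the first index with $p_1+\dots+p_r\ge1/2$. With probability at least $1/2$, the basis contains none of $e_1,\dots,e_{r-1}$, and then $\theta\le s^*_{e_r}$. By Lemma~\ref{lem:phase}, the phase then returns or removes all of $e_1,\dots,e_r$. In the latter case, \eqref{eq:marginal} and monotonicity show that $\Psi$ drops by at least $p_1+\dots+p_r\ge1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
By Lemma~\ref{lem:phase} and induction over the phases, Algorithm~\ref{alg:random} returns a conclusive set. The potential never increases, so the event in Lemma~\ref{lem:potential} can occur at most $2m(1+\ln(n/m))+1$ times. The number of phases is therefore $O(m\log n)$ in expectation and, by a Chernoff bound, with high probability. Each phase uses $O(m\log n)$ rounds on programs with at most $3n$ columns and $m$ rows, and Theorem~\ref{thm:framework} bounds the cost of a round. Applying the algorithm twice, as in Lemma~\ref{lem:extract}, gives an optimal solution.
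\end{proof}

\appendix
\section{From Interior Point Methods to Approximate Solvers}\label{app:solvers}

In this appendix we state the two published solvers that we use, check that they meet Definition~\ref{def:solver}, and prove the corollaries.

\begin{theorem}[\cite{Bra20}]\label{thm:brand}
Let $\min\{\tilde c^\top x:\tilde Ax=\tilde b,\ x\ge0\}$ be a feasible program with $N$ variables and no redundant equations. Suppose that every feasible point has $\|x\|_1\le D$. For any $\delta\in(0,1]$, one can deterministically compute in $\otilde(N^{\omc}\log(N/\delta))$ time a vector $x\ge0$ whose cost exceeds the optimum by at most $\delta\|\tilde c\|_\infty D$ and that satisfies
$\|\tilde Ax-\tilde b\|_1\le\delta\big(D\sum_{i,j}|\tilde A_{ij}|+\|\tilde b\|_1\big)$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
Take an instance of Definition~\ref{def:solver} with $k$ variables, and add slack variables for the constraints $z\le u$. Theorem~\ref{thm:brand} applies with $N=2k$ and $D=kR$. The cost error and the $\ell_1$-norm of the residual are both $O(\delta k^3R^2)$. Replace the output $z$ by $\min\{z,u\}$. This moves $z$ by at most the residual in $\ell_1$-norm, so the cost error and the largest violation of an equation become $O(\delta k^3R^3)$. Hence $\delta=\Theta(k^{-3}R^{-4})$ suffices, and $\Time(k,r,R)=\otilde(k^{\omc}\log R)$. Now apply Theorem~\ref{thm:det}.
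\end{proof}

\begin{theorem}[\cite{BLL21}]\label{thm:tall}
Let $\min\{w^\top z:Mz=g,\ l\le z\le u\}$ be a feasible program with $k$ variables and $r$ independent equations. Let $W$ bound the absolute values of all its entries and the ratio $\max_j(u_j-l_j)/\min_j(u_j-l_j)$. For any $\delta>0$, a randomized algorithm running in $\otilde((kr+r^{2.5})\log(W/\delta))$ time returns, with high probability, a vector $z$ with $l\le z\le u$ and $\|Mz-g\|_\infty\le\delta$ whose cost exceeds the optimum by at most $\delta$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:rand}]
Variables that occur in no equation can be optimized separately. For the others, apply Theorem~\ref{thm:tall} with $l=0$, $W=R$ and $\delta=1/R$. Repeat each call $O(\log n)$ times, and keep the cheapest output that satisfies the bounds and the residual condition. All calls then meet Definition~\ref{def:solver} with high probability, each in time $\otilde((nm+m^{2.5})\log\kappa)$. Use Theorem~\ref{thm:det} if $n\le m^2$, and Theorem~\ref{thm:rand} otherwise.
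\end{proof}

\end{document}
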